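# On 3D Navier–Stokes Equations: Subcritical Steady States of the Linearly Stable Kolmogorov Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kolmogorov flow in the periodic cube is linearly stable at every Reynolds number, and it attracts all two-dimensional flows. Computations indicate that it does not attract all three-dimensional flows. We prove this. For every sufficiently small viscosity $\nu$ there are at least $c\nu^{-1/3}$ other smooth steady states, at distance of order $\nu^{2/3}$ from the laminar flow. The construction starts from a Fourier mode on the boundary of the unstable disk. A small amount of this mode generates streamwise rolls and streaks, and the streaks offset its viscous decay. The rolls are found from an explicit Volterra system, and the planar part of the flow is controlled by an Energy–Casimir argument. The proof uses no numerical computation.

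## I. Introduction

In [VG16], van Veen and Goto studied the flow in a periodic cube under a sinusoidal force. Its steady states solve
$$\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u+\nu\sin y\,e_1,\qquad \operatorname{div}\mathbf u=0,\qquad \int\mathbf u=0. \tag{I.1}$$
They showed that the laminar flow $\mathbf u_L=\sin y\,e_1$ is linearly stable for all $\nu$, and they found other steady states numerically. Similar states had been computed in plane Couette flow by Nagata [Nag90]. Waleffe [Wal97] explained them by a cycle of rolls, streaks and waves. Formal asymptotic theories of this cycle are given in [HS91, HS10], and at small spanwise scales in [Deg15].

Proving that a shear flow can be linearly stable at all Reynolds numbers without being globally stable is the problem of subcritical transition. Yudovich [Yud03] lists it for Couette and pipe flow. The rigorous results known to us are of three other kinds.

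1. In two dimensions $\mathbf u_L$ is linearly stable [MS61] and attracts every solution [Mar86].
2. In three dimensions, sufficiently small perturbations decay. See [BGM17] for Couette flow, and [LWZ20] for Kolmogorov flow in boxes shorter than ours.
3. There are non-laminar *inviscid* steady states near Couette flow [LL11] and near Kolmogorov flow [CEW23].

We know of no earlier proof that (I.1) has a second solution in the cube.

In this paper we consider (I.1) on $\mathbb T_L=\mathbb R^3/(2\pi\mathbb Z\times2\pi\mathbb Z\times L\mathbb Z)$, for any $L>0$. Theorem VII.1 gives, for all small $\nu$, smooth solutions
$$\mathbf u=\sin y\,e_1+A\sin x\,e_2+O(\nu),\qquad A\asymp\nu^{2/3},$$
with spanwise period of order $\nu^{1/3}$. Thus Marchioro's global stability theorem fails in three dimensions.

Our starting point is the unstable disk of Li [Li00]. The linearization at a one-mode flow splits into three-term recurrences along lines of wave vectors, called classes. A combination of energy and enstrophy is conserved on each class, and it is definite if the class misses a certain disk. See [LLS04, DM24] for the resulting eigenvalue counts.

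For (I.1) the mode $\sin x\,e_2$ lies on the boundary of that disk. We use this in three ways:

- The mode decays only at the viscous rate $\nu$.
- Adding it to $\mathbf u_L$ gives an exact Euler steady state.
- The same quadratic form inverts the planar linearization at that state.

What remains is to find a spanwise instability of the two-mode state, and to show that its Reynolds stress feeds the mode $\sin x\,e_2$. The instability is of the type described formally in [BL60, Cra82]. The sign of the feedback is the central point, and it is proved in Lemmas IV.3 and IV.4.

We write $\langle t\rangle=1+|t|$. The symbol $\|\cdot\|$ denotes the $L^2$ norm in the cross-stream variable.

Section II formulates the problem. Section III treats linear stability and a resolvent estimate. Section IV solves a limit eigenvalue problem. Sections V and VI invert the planar and spanwise-dependent linearizations. Section VII constructs the steady states, and Section VIII concludes.

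## II. The Formulation of the Problem

We seek solutions of period $2\pi/\gamma$ in $z$. Put
$$\varepsilon=\gamma^{-1}\le\tfrac14,\qquad \beta=\nu\gamma^3\le1,\qquad h=\beta^{1/3},\qquad y=\varepsilon\eta,\qquad z=\varepsilon\zeta,$$
and write
$$\mathbf u=\big(\varepsilon(U+u),\ \varepsilon^2(b\sin x+v),\ \varepsilon^2w\big),\qquad U=\varepsilon^{-1}\sin\varepsilon\eta. \tag{II.1}$$
The amplitude $b=\beta a>0$ is unknown. Define
$$\Delta_H=\varepsilon^2\partial_x^2+\partial_\zeta^2,\qquad \Delta_\varepsilon=\Delta_H+\partial_\eta^2,\qquad \mathcal D_0=U\partial_x-\beta\Delta_\varepsilon,\qquad \mathcal D=\mathcal D_0+b\sin x\,\partial_\eta .$$
The field $(U,b\sin x,0)$ is a steady Euler flow. Hence (I.1) becomes, for $\psi=(u,v,w)$ with $u_x+v_\eta+w_\zeta=0$,
$$\mathcal D\psi+U'v\,e_1+b\cos x\,u\,e_2+(\varepsilon^2\Pi_x,\Pi_\eta,\Pi_\zeta)=f-\beta b\varepsilon^2\sin x\,e_2,\qquad f=-\operatorname{div}(\psi\otimes\psi). \tag{II.2}$$

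**Definition (Symmetric fields).** A field $\psi$ is symmetric if its values at $(-x,-\eta,\zeta)$, $(x+\pi,\pi/\varepsilon-\eta,\zeta)$ and $(x,\eta,-\zeta)$ are respectively $(-u,-v,w)$, $(u,-v,w)$ and $(u,v,-w)$, evaluated at $(x,\eta,\zeta)$.

Equation (II.2) respects these symmetries, and we use only symmetric fields. They have mean zero. They are determined by their values on the cell $|\eta|\le\pi/2\varepsilon$, where $U$ vanishes only at $\eta=0$.

We expand in $e^{i(\alpha x+j\zeta)}$ and set $\Lambda^2=j^2+\varepsilon^2\alpha^2$ and $D=(\Lambda^2-\partial_\eta^2)^{1/2}$.

**The modes $j\ne0$.** Let $\varpi=u_\zeta-\varepsilon^2w_x$ and $q=(\Delta_\varepsilon+\varepsilon^2)v$. Then
$$\Delta_Hu=\varpi_\zeta-\varepsilon^2v_{x\eta},\qquad \Delta_Hw=-\varpi_x-v_{\eta\zeta}. \tag{II.3}$$
We eliminate $\Pi$ and use $U''=-\varepsilon^2U$. On these modes (II.2) is equivalent to the Squire and Orr–Sommerfeld equations
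$$\mathcal D\varpi+U'v_\zeta-\varepsilon^2b\cos x\,w_\eta=\partial_\zeta f_1-\varepsilon^2\partial_xf_3, \tag{II.4}$$
$$\mathcal Dq+b\big[\Delta_H(\cos x\,u)-\cos x\,u_{\eta\eta}\big]+\varepsilon^2\big[\beta\Delta_\varepsilon v+2b\cos x\,v_{x\eta}-2b\sin x\,v_\eta\big]=\Delta_Hf_2-\partial_\eta(\partial_xf_1+\partial_\zeta f_3). \tag{II.5}$$
We write this pair as $\mathcal L(b)\psi=N(\psi,\psi)$. Here $N$ is symmetric and bilinear, and $\mathcal L(b)=\mathcal L(0)+b\mathcal L_1$.

**The modes $j=0$.** Denote the $\zeta$-average by a bar. Write $\bar\psi=(\chi_\eta,-\chi_x,0)$, $\Omega=\Delta_\varepsilon\chi$ and $\Theta=\Omega+\varepsilon^2\chi$. The planar vorticity equation is
$$\mathcal D\Theta+\beta\varepsilon^2\Omega=F[\psi]+\beta b\varepsilon^4\cos x, \tag{II.6}$$
where
$$F[\psi]=-\partial_\eta\big(\partial_x\overline{u^2}+\partial_\eta\overline{uv}\big)+\varepsilon^2\partial_x\big(\partial_x\overline{uv}+\partial_\eta\overline{v^2}\big).$$
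On the mode $e^{i(\alpha x+n\varepsilon\eta)}$ we have $\Theta=\big(1-(\alpha^2+n^2)^{-1}\big)\Omega$. So $\int\Omega\Theta$ is, up to sign, the invariant of [Li00].

## III. Linear Stability and a Resolvent Estimate

The following is known [VG16]. We include the proof because it identifies the marginal mode.

**Theorem III.1.** For all $\nu>0$ and $L>0$, every eigenvalue $\lambda$ of the linearization at $\mathbf u_L$ has negative real part.

*Proof.* Take a mode $e^{i(\alpha x+\kappa z)}$ with cross-stream velocity $v=\sum v_ne^{iny}$, and put $K_n^2=\alpha^2+\kappa^2+n^2$. Then $\lambda\Delta v+i\alpha\sin y\,(\Delta+1)v=\nu\Delta^2v$. Pairing with $(\Delta+1)v$ gives
$$\operatorname{Re}\lambda\sum K_n^2(K_n^2-1)|v_n|^2=-\nu\sum K_n^4(K_n^2-1)|v_n|^2 .$$
If $\alpha\neq0$, the class misses the open unit disk. Then $\operatorname{Re}\lambda\le-\nu$, unless $v$ is supported on $K_n=1$, in which case $\lambda=-\nu$. If $\alpha=0$, the equation for $v$ is the heat equation. If $v=0$, the remaining component solves an advection–diffusion equation. $\Box$

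The next estimate is proved by a standard multiplier argument (compare [LWZ20]).

**Lemma III.1.** Let $\alpha\ne0$ and $k=h|\alpha|^{2/3}$. If $\mathcal D_0g=f_0+f_1$ on the mode $(\alpha,j)$, then, with an absolute constant,
$$\beta^{1/2}\|Dg\|+k^{1/2}\|g\|+\big\||\alpha U|^{1/2}g\big\|\lesssim k^{-1/2}\|f_0\|+\beta^{-1/2}\|D^{-1}f_1\| .$$

*Proof.* Call the two sides $\mathcal N$ and $\mathcal F$. Put $d=(\beta/|\alpha|)^{1/3}$ and $m=U(U^2+d^2)^{-1/2}$, so that $|m'|\lesssim1/d$.

The real part of the pairing with $g$ gives $\beta\|Dg\|^2\lesssim\mathcal F\mathcal N$. The imaginary part of the pairing with $mg$ gives
$$|\alpha|\int Um|g|^2\lesssim\mathcal F\mathcal N+\beta^{1/2}\|Dg\|\,\mathcal N .$$
The set $\{|U|\le d\}$ consists of two intervals of length $O(d)$. Therefore $k\|g\|^2\lesssim|\alpha|\int Um|g|^2+\beta\|g'\|^2$. Together these give $\mathcal N^2\lesssim\mathcal F\mathcal N+\mathcal F^{1/2}\mathcal N^{3/2}$. $\Box$

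**Lemma III.2.** Let $\ell(\eta)$ solve $\mathcal D_0\ell=1$ on the mode $(1,0)$. Then
$$\|\ell\|\lesssim h^{-1/2},\qquad \|D\ell\|\lesssim h^{-3/2},\qquad \|\ell\|_{L^1}\lesssim\log\frac1{\varepsilon h},\qquad \int\ell=\beta\|D\ell\|^2 .$$
As $\varepsilon\to0$, $\ell$ converges weakly in $H^1$ on the cell to
$$\ell^0(\eta)=\int_0^\infty e^{-i\xi\eta-\beta\xi^3/3}\,d\xi ,$$
and $\liminf\int\ell\ge\pi$. The convergence also holds if $\beta$ tends to a positive limit at the same time.

*Proof.* The function $-iU/(U^2+h^2)$ solves the equation up to an error of norm $O(h^{1/2})$. Lemma III.1, applied to the difference, gives the three bounds.

Since $\ell(-\eta)=\overline{\ell(\eta)}$, the integral of $\ell$ is real, and the energy identity gives its value.

Any weak limit solves $i\eta\ell-\beta\ell''=1$ in $H^1(\mathbb R)$, so it equals $\ell^0$. Finally, $\beta\|(\ell^0)'\|^2=\pi$. $\Box$

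## IV. The Point Spectrum of the Limit System: A Volterra Equation Study

Set $\varepsilon=0$ and $f=0$ in (II.4)–(II.5), and take $u,v$ proportional to $\cos j\zeta$. On $\mathbb T\times\mathbb R$ this gives
$$\mathcal Du=-v,\qquad \mathcal Dq=b\cos x\,(\partial_\eta^2+j^2)u,\qquad q=(\partial_\eta^2-j^2)v, \tag{IV.1}$$
where now $\mathcal D=\eta\partial_x+b\sin x\,\partial_\eta-\beta(\partial_\eta^2-j^2)$.

A solution is called *admissible* if it is real, is odd under $(x,\eta)\mapsto(-x,-\eta)$, and satisfies $\sum_\alpha\langle\alpha\rangle(\|u_\alpha\|_{H^1}+\|q_\alpha\|_{H^1})<\infty$.

Rescaling $\eta$ turns the problem with parameters $(j,\beta,a)$ into the problem with $(1,j^3\beta,a/j)$. So we first take $j=1$. In this section $a$ is bounded, and constants do not depend on $\beta$ unless stated otherwise.

### The reduction to one function

Write the Fourier transforms in $\eta$ as $\hat u_\alpha=i\beta P_\alpha(\xi)$ and $\hat q_\alpha=i\beta Q_\alpha(\xi)$. These are real, with $P_{-\alpha}(\xi)=-P_\alpha(-\xi)$ and likewise for $Q$.

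The operator $\eta\partial_x$ becomes $-\alpha\partial_\xi$. For $\alpha\ge1$, the inverse of $-\alpha\partial_\xi+\beta(1+\xi^2)$ is
$$\mathcal G_\alpha f(\xi)=\frac1\alpha\int_\xi^\infty\exp\Big(-\frac\beta\alpha\int_\xi^s(1+t^2)\,dt\Big)f(s)\,ds .$$
Put $r=Q_0$ and $g=\beta P_0$. Then (IV.1) reads
$$\begin{aligned}
Q_\alpha&=\tfrac{\beta a}2\,\mathcal G_\alpha\big[(1-\xi^2)(P_{\alpha-1}+P_{\alpha+1})-\xi(Q_{\alpha-1}-Q_{\alpha+1})\big],\\
P_\alpha&=\mathcal G_\alpha\big[(1+\xi^2)^{-1}Q_\alpha-\tfrac{\beta a}2\xi(P_{\alpha-1}-P_{\alpha+1})\big],\\
r&=\frac a2\,\frac{H(\xi)-H(-\xi)}{1+\xi^2},\qquad H=\xi Q_1+(1-\xi^2)P_1,\\
g&=\frac r{(1+\xi^2)^2}+\frac{\beta a}2\,\frac{\xi\,(P_1(\xi)+P_1(-\xi))}{1+\xi^2}.
\end{aligned} \tag{IV.2}$$

Let $W=(P_\alpha,Q_\alpha)_{\alpha\ge1}$, and write the third equation as $r=aRW$. Insert the last two equations into the first two, keeping $r$ only in the term $g^0=r/(1+\xi^2)^2$. Then insert the first equation into the second. The result is
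$$W=aSr+TW,\qquad r=aRW. \tag{IV.3}$$
The vector $Sr$ has only the component $\alpha=1$, given by
$$Q_1=\tfrac12\mathcal G_1[(1-\xi^2)g^0],\qquad P_1=\mathcal G_1\big[(1+\xi^2)^{-1}Q_1-\tfrac12\xi g^0\big].$$
The operator $T$ is a polynomial in $a$.

**Definition (The spaces).** The space $\mathcal R$ consists of the odd functions with $|r|\lesssim\langle\xi\rangle^{1/2}$. The space $\mathcal W$ consists of the $W$ with
$$|P_\alpha|\lesssim\varrho_\alpha\begin{cases}\langle\xi\rangle^{-5/4},&\xi\ge0,\\1,&\xi\le0,\end{cases}\qquad |Q_\alpha|\lesssim\varrho_\alpha\begin{cases}\langle\xi\rangle^{-1/4},&\xi\ge0,\\\langle\xi\rangle^{3/4},&\xi\le0,\end{cases}$$
where $\varrho_\alpha=\alpha^{-20}(1+h|\xi|/\alpha)^{-3}$. The space $\mathcal W^0$ is defined in the same way with $\varrho_\alpha=1$. In each case the norm is the best constant.

**Lemma IV.1.** For $\beta\le1$, in both $\mathcal W$ and $\mathcal W^0$,
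$$|RW|\lesssim\varrho_1\|W\|,\qquad \|S\|\lesssim1,\qquad \|T\|\lesssim ah^{3/4},\qquad \|\partial_aT\|\lesssim h^{3/4}.$$

*Proof.* The bound on $R$ is immediate. For $\mathcal G_\alpha$ we have
$$|\mathcal G_\alpha f(\xi)|\le\min\Big(\int_\xi^\infty|f|,\ \ \beta^{-1}\sup_{s\ge\xi}\frac{|f(s)|}{1+s^2}\Big). \tag{IV.4}$$
Moreover $\int_\xi^st^2dt\ge(s-\xi)^3/12$, so $\mathcal G_\alpha1\lesssim h^{-1}$. It follows that, for $0\le n\le2$,
$$\mathcal G_\alpha(\beta\langle s\rangle^n)\lesssim h^{2-n}\quad\text{on }\mathbb R,\qquad \mathcal G_\alpha(\beta\langle s\rangle^n)\lesssim\langle\xi\rangle^{n-2}\quad\text{for }\xi\ge0 .$$

The ratio $\varrho_\alpha(s)/\varrho_\alpha(\xi)$ is absorbed by half of the exponent in $\mathcal G_\alpha$. Also $\varrho_{\alpha\pm1}\lesssim\varrho_\alpha$. So in estimating $T$ we may ignore $\varrho$.

By (IV.4), the map $Q_\alpha\mapsto\mathcal G_\alpha[Q_\alpha/(1+\xi^2)]$ sends the weight of $Q$ to the weight of $P$. It remains to treat the terms that carry the factor $\beta a$. Let $\|W\|=1$. Then $|Q_0|\lesssim1$, and the part of $P_0$ assigned to $T$ is $O(\langle\xi\rangle^{-1})$. Apart from the factor $a$, these terms are bounded as follows.

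| Equation | Range of $s$ | Source | Bound on its image |
|---|---|---|---|
| $Q$ | $s\ge0$ | $\beta\langle s\rangle$ | $h$; also $\langle\xi\rangle^{-1}$ if $\xi\ge0$ |
| $Q$ | $s\le0$ | $\beta\langle s\rangle^2$ | $\min(1,\beta\langle\xi\rangle^3)$; zero if $\xi\ge0$ |
| $P$ | $s\ge0$ | $\beta$ | $h^2$; also $\langle\xi\rangle^{-2}$ if $\xi\ge0$ |
| $P$ | $s\le0$ | $\beta\langle s\rangle$ | $h$; zero if $\xi\ge0$ |

Each bound is at most a constant times $h^{3/4}$ times the required weight.

For $S$, the sources are $O(\langle s\rangle^{-1-n})$, with $n=\frac12$ for $Q$ and $n=\frac32$ for $P$. For $\xi\ge0$, (IV.4) bounds their images by $\langle\xi\rangle^{-n}(1+h\xi)^{-3}$. For $\xi\le0$, splitting the integral at $s=\xi/2$ gives the bound $(1+h|\xi|)^{-3}$. $\Box$

When $\|T\|<1$, the system (IV.3) is equivalent to
$$r=\mathcal K_\beta(a)r,\qquad \mathcal K_\beta(a)=a^2R(1-T)^{-1}S .$$

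**Lemma IV.2.** As $\beta\to0$, $\mathcal K_\beta(a)\to a^2K$ in operator norm on $\mathcal R$, together with its $a$-derivative. In the variable $\theta=\arctan\xi$,
$$Kr(\theta)=\frac14\int_{-\pi/2}^{\pi/2}\Big[\cos2\theta\cos2\theta'\,|\theta-\theta'|-\tfrac12\sin2|\theta-\theta'|\Big]r(\theta')\,d\theta'. \tag{IV.5}$$

*Proof.* By Lemma IV.1 it suffices to consider $RS$. On the unit ball of $\mathcal R$, the functions $RSr$ are uniformly bounded. By dominated convergence they converge locally uniformly in $\xi$, and uniformly in $r$, to the functions obtained by replacing $\mathcal G_1$ with $\int_\xi^\infty$. The weight $\langle\xi\rangle^{1/2}$ turns this into convergence in norm.

In the limit, Fubini's theorem gives
$$2H(\xi)=\int_\xi^\infty\big[(1-\xi^2)(1-s^2)(\arctan s-\arctan\xi)-(s-\xi)(1+\xi s)\big]g^0(s)\,ds .$$
Substituting $\xi=\tan\theta$ and $s=\tan\theta'$, and using that $r$ is odd, gives (IV.5). $\Box$

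### The critical mode

**Lemma IV.3.** The largest eigenvalue $\lambda_0$ of $K$ on odd functions is positive and simple. Let $r_0$ be a corresponding eigenfunction and $g_0=r_0/(1+\xi^2)^2$. Then
$$C_0:=\iint_{s+t>0}(s+t)(1-st)\,g_0(s)g_0(t)\,ds\,dt>0 .$$

*Proof.* The kernel in (IV.5) is continuous and symmetric, and $\mathcal R\subset L^1(d\theta)$. So $K$ is compact, and its nonzero spectrum is that of a self-adjoint operator.

Put $A(\theta)=\sin2\theta-2\theta\cos2\theta$ and $B(\theta)=\cos2\theta$. On odd functions, for $\theta>0$,
$$4Kr(\theta)=B(\theta)\int_0^\theta Ar+A(\theta)\int_\theta^{\pi/2}Br .$$
Both $A$ and $B$ are positive on $(0,\pi/4)$. Testing with a nonnegative function supported there shows that $\lambda_0>0$.

Once the number $\int_0^{\pi/2}Br$ is given, the eigenvalue equation is a Volterra equation, and it determines $r$. Hence $\lambda_0$ is simple.

Since $g_0$ is odd,
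$$C_0=-\tfrac12\iint|s-t|(1+st)g_0(s)g_0(t)\,ds\,dt=-\tfrac14\iint\sin2|\theta-\theta'|\,r_0(\theta)r_0(\theta')\,d\theta\,d\theta' .$$
Put $\phi=r_0\cos2\theta$, which has integral zero. Comparison with (IV.5) gives
$$C_0=2\lambda_0\int r_0^2\,d\theta-\tfrac12\iint|\theta-\theta'|\phi(\theta)\phi(\theta')\,d\theta\,d\theta'=2\lambda_0\int r_0^2\,d\theta+\int\Big(\int_{-\pi/2}^\theta\phi\Big)^2d\theta>0 .\qquad\Box$$

**Theorem IV.1 (Critical Mode Theorem).** For every sufficiently small $\beta$ there is a number $a_\beta$, tending to $a_0=\lambda_0^{-1/2}$ as $\beta\to0$, such that the following hold at $b=\beta a_\beta$.

1. For $j=1$, the admissible solutions of (IV.1) are the multiples of one solution $Z_*=(u_*,v_*)$. It can be normalized so that $\|W\|_{\mathcal W}\lesssim1$ and $r\to r_0$ in $\mathcal R$.
2. Write (IV.1) for $j=1$ as $\mathcal L^0(b)Z=0$. Then $\mathcal L^0(b)Z+\partial_b\mathcal L^0Z_*=0$ has no admissible solution.
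3. For $j\ge2$, the only admissible solution is zero.

*Proof.* We first show that admissible solutions have $W\in\mathcal W^0$. In this step constants may depend on $\beta$.

We have $P_\alpha,Q_\alpha\in\langle\xi\rangle^{-1}L^2$, and the equations put their derivatives in $\langle\xi\rangle L^2$. So they are bounded, uniformly in $\alpha$. They satisfy (IV.2), because the homogeneous solutions grow at $+\infty$. Hence $r$ is bounded and $g=O(\langle\xi\rangle^{-1})$.

On $\xi\ge0$, three applications of (IV.4) give in turn
$$P_\alpha=O(\langle\xi\rangle^{-1}),\qquad Q_\alpha=O(\langle\xi\rangle^{-1}),\qquad P_\alpha=O(\langle\xi\rangle^{-2}).$$
Thus $W\in\mathcal W^0$. The same argument applies to the equation in claim 2. Conversely, a solution of (IV.3) with $W\in\mathcal W$ is admissible.

By Lemmas IV.2 and IV.3, for $a$ near $a_0$ the operator $\mathcal K_\beta(a)$ has a simple eigenvalue $\lambda_\beta(a)$ that is $C^1$-close to $a^2\lambda_0$. The rest of its spectrum stays away from $1$. Define $a_\beta$ by $\lambda_\beta(a_\beta)=1$. This proves claim 1.

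Suppose $Z$ solves the equation in claim 2. Then $Z_*+tZ$ solves (IV.3) at amplitude $b+t$ with an error $O(t^2)$ in $\mathcal W^0\times\mathcal R$. Applying the spectral projection gives $1-\lambda_\beta(a_\beta+t/\beta)=O(t^2)$. This contradicts $\lambda_\beta'\ne0$.

For claim 3, pass to the parameters $\beta'=j^3\beta$ and $a'=a_\beta/j$. There are three cases.

- If $\beta'\le1$ and $a'$ is below an absolute constant, Lemma IV.1 gives $\|T\|<1$ and $\|\mathcal K_{\beta'}(a')\|<1$.
- If $\beta'\ge1$ and $a'<1$, the energy identities for (IV.1) give $\|Du\|\le\|q\|/\beta'$ and $\|Dq\|\le a'\|Du\|$ in $L^2(\mathbb T\times\mathbb R)$. So the solution vanishes.
- A bounded set of values of $j$ remains. For these, $1-(a_0/j)^2K$ is invertible because $\lambda_0$ is the largest eigenvalue. Lemma IV.2 then applies once $\beta$ is small. $\Box$

### The Reynolds stress of the critical mode

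Write $(u,v)=(u_*,v_*)$ and $a=a_\beta$, and define
$$G=-\tfrac12\big(\partial_x(u^2)+\partial_\eta(uv)\big),\qquad M=\int(\ell^0)'G_1\,d\eta+\frac{ia}2\int\ell^0G_0\,d\eta .$$
Subscripts denote Fourier coefficients in $x$.

**Lemma IV.4.** We have $\sum_\alpha\|G_\alpha\|\lesssim\beta$ and $\|G_2\|\lesssim\beta h^{3/4}$. Moreover $M/\beta\to a_0C_0/8\pi>0$ as $\beta\to0$.

*Proof.* *Bounds.* Put $V_\alpha=-Q_\alpha/(1+\xi^2)$, so that $\hat v_\alpha=i\beta V_\alpha$.

From (IV.2), $|r|\lesssim\varrho_1$ and $|g|\lesssim\langle\xi\rangle^{-4}$, and $g\to g_0$ pointwise. Since $u_0$ and $v_0$ are odd,
$$|u_0|\lesssim\min(1,|\eta|),\qquad |u_0'|\lesssim1,\qquad \|v_0\|_{H^1}\lesssim\beta,\qquad |v_0|\lesssim\beta|\eta|^{1/2}.$$

For $\alpha\ge1$ we use the bound on $W$, and we read $P_\alpha'$ and $Q_\alpha'$ from the differential equations. With an additional factor $\alpha^{-10}$ on each right side,
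$$\|v_\alpha\|+\|v_\alpha\|_\infty+\|\eta u_\alpha\|+\|\eta v_\alpha'\|\lesssim\beta,\qquad \|v_\alpha'\|\lesssim\beta h^{-1/4},$$
$$\|u_\alpha\|\lesssim\beta h^{-1/2},\qquad \|u_\alpha\|_\infty\lesssim\beta h^{-1},\qquad \|u_\alpha'\|\lesssim\beta h^{-3/2}.$$
For $\alpha\ge2$ every bound gains a factor $h^{3/4}$, because these components of $W$ come from $TW$.

Consequently the terms of $G$ that contain $u_0$ have norm $O(\beta)$, and those in $G_2$ have norm $O(\beta h^{3/4})$. All other terms have norm $O(\beta h^{3/2})$. This proves the two bounds.

*Terms of $M$ without $u_0$.* We have $|\partial_\eta^n\ell^0|\lesssim(h+|\eta|)^{-1-n}$. The terms of $G_0$ without $u_0$ therefore contribute $O(\beta h)$.

A product of two nonzero harmonics in $G_1$ contains a harmonic with $|\alpha|\ge2$. Such products contribute $O(\beta h^{3/4})$.

The product $u_1v_0$ contributes at most a constant times $\beta\big\||\eta|^{1/2}(\ell^0)''\big\|\,\|u_1\|\lesssim\beta h^{1/2}$.

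*Terms of $M$ with $u_0$.* Put $e(\xi)=e^{-\beta\xi^3/3}$. These terms equal $\beta I/4\pi$, where
$$I=\int_0^\infty e(\xi)\Big[2\xi\,(g*P_1)+\xi^2(g*V_1)-\tfrac a2\,\xi\,(g*V_0)\Big]d\xi .$$
By (IV.2),
$$V_1=P_1'-\beta(1+t^2)P_1-\tfrac a2t(g-\beta P_2),\qquad -V_0=(1+t^2)g-\varphi,$$
where $\varphi(t)=\frac{\beta a}2t(P_1(t)+P_1(-t))$. Substitute these, and integrate the resulting term $(\xi^2\,g*P_1)'$ by parts:
$$\begin{aligned}
I={}&\frac a2\iint_{s+t>0}e(s+t)(s+t)(1-st)g(s)g(t)\,ds\,dt-\frac a2\int_0^\infty e\,\xi\,(g*\varphi)\,d\xi\\
&+\beta\int_0^\infty e\,\xi^2\int g(s)\Big[(2\xi s-s^2-1)P_1(\xi-s)+\tfrac a2(\xi-s)P_2(\xi-s)\Big]ds\,d\xi .
\end{aligned}$$

The first term tends to $a_0C_0/2$ by dominated convergence.

For the second, Parseval's identity and $|u_0|\lesssim|\eta|$ give the bound $\|\eta(\ell^0)'\|\,\|\varphi\|\lesssim h$.

In the third, split the inner integral at $s=\xi/2$ and use the decay of $P_1$ and $P_2$ on the positive axis. The inner integral is $O(\langle\xi\rangle^{-1/4})$, so this term is $O(h^{1/4})$. $\Box$

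**Definition (The approximate mode).** Let $\beta_*$ be a small value of $\beta$, to be fixed in Section V. Let $b_*=\beta_*a_{\beta_*}$, and let $(u_*,v_*)$ be the corresponding critical mode. Take an even cutoff $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $\Psi_*^\varepsilon$ be the symmetric divergence-free field, with zero $\zeta$-average, for which $(u,v)=\vartheta(\varepsilon\eta)(u_*,v_*)\cos\zeta$ on the cell. Put
$$G^\varepsilon=-\partial_x\overline{u^2}-\partial_\eta\overline{uv}$$
for this field. On the cell, $G^\varepsilon\to G$ in $\ell^1_\alpha L^2_\eta$ as $\varepsilon\to0$.

## V. The Planar Modes: An Energy–Casimir Study

For a planar field $X$ with vorticity $\Omega$, and for a mean-zero source $F$, put
$$\|X\|_+=\sum_\alpha\|D\Omega_\alpha\|,\qquad \|F\|_-=\sum_\alpha\|D^{-1}F_\alpha\| .$$
We consider the problem
$$\mathcal D\Theta+\beta\varepsilon^2\Omega=F+\mu\cos x,\qquad \int\Omega\cos x=0, \tag{V.1}$$
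for the unknowns $X$ and $\mu\in\mathbb R$.

**Theorem V.1.** If $\beta_*$ is sufficiently small, there are $C,\delta_0,\mu_*>0$ such that the following hold whenever $\varepsilon+|\beta-\beta_*|+|b-b_*|\le\delta_0$.

1. Problem (V.1) has a unique symmetric solution, and $\|X\|_++|\mu|\le C\|F\|_-$.
2. If $\|F-\partial_\eta G^\varepsilon\|_-\le\delta_0$, then $\mu\ge\mu_*$.

*Proof of claim 1.* Let $\Omega^\perp$ be the part of $\Omega$ orthogonal to $\cos x$ and $\cos\varepsilon\eta$. These are the two symmetric modes on the boundary of the disk. The function $\Theta$ does not see them, and on every other mode $\frac12\le\Theta/\Omega^\perp\le1$.

The left side of (V.1) equals $(U\partial_x+b\sin x\,\partial_\eta)\Theta-\beta\Delta_\varepsilon\Omega$. Its pairing with $\Theta$ is at least $\beta\|D\Theta\|_{L^2}^2$. The Lax–Milgram theorem therefore gives a unique $\Theta$ that solves (V.1) modulo the two boundary modes, and
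$$\beta\|D\Theta\|_{L^2}\lesssim\|D^{-1}F\|_{L^2}. \tag{V.2}$$
The two remaining equations determine $\mu$ and the coefficient of $\cos\varepsilon\eta$ in $\Omega$.

Multiply the harmonic $\alpha=1$ of (V.1) by $\ell$ and integrate. Since $\int\Theta_1=0$,
$$\frac\mu2\int\ell=-\int\ell F_1+\frac b{2i}\int\ell\,(\Theta_0'-\Theta_2')+\beta\varepsilon^2\int\ell\,\Omega_1. \tag{V.3}$$
For $\alpha\neq0$ we have $\varepsilon\|\Omega_\alpha\|\lesssim\|D\Theta_\alpha\|$. So (V.2) and Lemma III.2 give $|\mu|\lesssim\|F\|_-$. Lemma III.1, applied to $\Theta_1-\frac\mu2\ell$, then gives $\|\Theta_1\|\lesssim\|F\|_-$.

The harmonic $\alpha=0$ reads
$$-\beta\Omega_0''+b\,(\sin x\,\Theta)_0'=F_0. \tag{V.4}$$
Hence $\|\Omega_0'\|\lesssim\|F\|_-$.

For $|\alpha|\ge2$, Lemma III.1 gives
$$\|D\Theta_\alpha\|\lesssim\|D^{-1}F_\alpha\|+|\alpha|^{-1/3}\sum_{|\alpha'-\alpha|\le1}\|D\Theta_{\alpha'}\| .$$
Sum this over large $|\alpha|$ and absorb the last term. The finitely many other harmonics are bounded by (V.2).

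*Proof of claim 2.* By claim 1 it suffices to show that $\liminf\mu>0$ when $F=\partial_\eta G^\varepsilon$ and $(\varepsilon,\beta,b)\to(0,\beta_*,b_*)$. We now use only constants independent of $\beta_*$, and we omit terms that vanish in this limit.

By Lemma IV.4 and (V.2), $\|D\Theta\|_{L^2}\lesssim1$. Then (V.3) gives $|\mu|\lesssim\beta h^{-3/2}$, and Lemma III.1 gives $\|\Theta_\alpha\|\lesssim\beta h^{-2}$ for all $\alpha\ne0$.

The source for $\Theta_2$ is $\partial_\eta\big(G_2^\varepsilon-\frac b{2i}(\Theta_1-\Theta_3)\big)$. Another application of Lemma III.1 gives
$$\|\Theta_2\|\lesssim h^{-2}\big(\beta h^{3/4}+\beta^2h^{-2}\big)\lesssim\beta h^{-5/4}.$$
So $\Theta_2$ contributes at most a constant times $b\|\ell'\|\,\|\Theta_2\|\lesssim\beta h^{1/4}$ to (V.3).

Next, $\Theta_0'=\Omega_0'+\varepsilon^2\chi_0'$ and $\|\varepsilon^2\chi_0'\|_\infty\lesssim\varepsilon^{1/2}\|\Omega_0'\|$. By the $L^1$ bound on $\ell$, the term $\varepsilon^2\chi_0'$ disappears in the limit.

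Integrating (V.4) gives $\beta\Omega_0'=b(\sin x\,\Theta)_0-G_0^\varepsilon$. There is no constant of integration, since all three terms are odd in $\eta$. The first term on the right contributes $O(\beta\|\ell\|\,\|\Theta_1\|)=O(\beta h^{1/2})$ to (V.3).

What is left of the right side of (V.3) is
$$\int\ell'G_1^\varepsilon+\frac{ia}2\int\ell\,G_0^\varepsilon .$$
The circle consists of two cells, so this tends to $2M$. Therefore
$$\liminf\ \frac\mu2\int\ell\ \ge\ 2M-O(\beta h^{1/4}).$$
By Lemma IV.4 the right side is positive when $\beta_*$ is small. Since $0<\int\ell\lesssim1$, the claim follows. $\Box$

From now on $\beta_*$ is fixed, and constants may depend on it.

## VI. The Spanwise Dependent Modes: A Compactness Study

For a symmetric divergence-free field $\Psi$ with $\bar\Psi=0$, put $p=\Lambda^{-1}\varpi$ and $\tilde q=\Lambda^{-2}q$. Define
$$\|\Psi\|_{\mathcal X}=\sum_{\alpha,j}\langle\alpha\rangle\Big(\|D(p,\tilde q)\|+|\alpha|^{1/3}\|(p,\tilde q)\|\Big).$$
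For right sides $(f^1,f^2)$ of (II.4)–(II.5), define
$$\|(f^1,f^2)\|_{\mathcal Y}=\sum_{\alpha,j}\langle\alpha\rangle\Big(\Lambda^{-1}\|D^{-1}f^1\|+\Lambda^{-2}\|D^{-1}f^2\|\Big).$$

Put $\kappa=1+|\alpha|/\Lambda$. Then $\kappa\lesssim\varepsilon^{-1}$ and $\kappa\lesssim\varepsilon^{-2/3}\langle\alpha\rangle^{1/3}$. By (II.3),
$$v=O(1)\tilde q,\qquad u=O(1)p+O(\varepsilon)\tilde q,\qquad w=O(\kappa)p+O(1)\tilde q, \tag{VI.1}$$
where each $O(\cdot)$ is a Fourier multiplier of the indicated size.

**Lemma VI.1.** For $\Psi,\Psi'\in\mathcal X$ and planar $X$,
$$\|N(\Psi,\Psi')\|_{\mathcal Y}\lesssim\varepsilon^{-5/3}\|\Psi\|_{\mathcal X}\|\Psi'\|_{\mathcal X},\qquad \|N(X,\Psi)\|_{\mathcal Y}\lesssim\varepsilon^{-7/2}\|X\|_+\|\Psi\|_{\mathcal X},$$
$$\|F[X]\|_-\lesssim\varepsilon^{-7/2}\|X\|_+^2 .$$
The quadratic map $\Psi\mapsto F[\Psi]$ is bounded from $\mathcal X$ to the norm $\|\cdot\|_-$, uniformly in $\varepsilon$.

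*Proof.* Let $|g|_2=\sum\langle\alpha\rangle\|g_{\alpha j}\|$ and $|g|_\infty=\sum\langle\alpha\rangle\|g_{\alpha j}\|_\infty$. Then $|fg|_2\le|f|_\infty|g|_2$. Put $|g|_1=|g|_2+|g_\eta|_2$.

For a symmetric stress $\Sigma$, the right sides of (II.4)–(II.5) with $f=-\operatorname{div}\Sigma$ have $\mathcal Y$-norm at most a constant times
$$|\kappa^2\Sigma_{11}|_2+|\kappa\Sigma_{13}|_2+|\Sigma_{33}|_2+|\Sigma_{22}|_2+|\kappa\Sigma_{12}|_1+|\Sigma_{23}|_1. \tag{VI.2}$$

If $\|\Psi\|_{\mathcal X}=1$, then (VI.1) gives
$$|(u,v)|_\infty+|(u,v)|_1+\big||\alpha|^{1/3}u\big|_2\lesssim1,\qquad |w|_\infty+|w|_1\lesssim\varepsilon^{-1},\qquad |w|_2\lesssim\varepsilon^{-2/3}.$$
Insert these bounds into (VI.2), using $\kappa^2\lesssim\varepsilon^{-5/3}\langle\alpha\rangle^{1/3}$. This proves the first estimate. The same bounds prove the last assertion, since the weight $\langle\alpha\rangle$ pays for one $x$-derivative.

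On planar modes of mean zero, $D\gtrsim\varepsilon\langle\alpha\rangle$ and $\|g\|_\infty\lesssim(\varepsilon\langle\alpha\rangle)^{-1/2}\|Dg\|$. So a planar field with $\|X\|_+=1$ satisfies
$$|u|_\infty\lesssim\varepsilon^{-3/2},\qquad |v|_\infty\lesssim\varepsilon^{-5/2},\qquad |u_\eta|_2+|\Omega|_2\lesssim\varepsilon^{-1},\qquad |v_\eta|_2\lesssim\varepsilon^{-2}.$$
With (VI.2), this proves the second estimate. The third follows from $F[X]=-\partial_x(u\Omega)-\partial_\eta(v\Omega)$. $\Box$

**Lemma VI.2.** The norms $\|\Psi_*^\varepsilon\|_{\mathcal X}$ and $\|\mathcal L_1\|_{\mathcal X\to\mathcal Y}$ are bounded uniformly in $\varepsilon$. As $(\varepsilon,\beta)\to(0,\beta_*)$,
$$\|\mathcal L(b_*)\Psi_*^\varepsilon\|_{\mathcal Y}\to0,\qquad \|F[\Psi_*^\varepsilon]-\partial_\eta G^\varepsilon\|_-\to0 .$$

*Proof.* The bound on $\mathcal L_1$ follows from (VI.1), because $\Lambda$ changes by a bounded factor under $\alpha\mapsto\alpha\pm1$.

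Since $W\in\mathcal W$, the norms $\|u_{*,\alpha}\|_{H^1}$ and $\|q_{*,\alpha}\|_{H^1}$ are $O(\langle\alpha\rangle^{-10})$. This bounds $\|\Psi_*^\varepsilon\|_{\mathcal X}$.

By (IV.1), $\eta\partial_xu_*$ and $\eta\partial_xq_*$ belong to $H^{-1}$. The functions $(U/\eta-1)\vartheta(\varepsilon\eta)$ are bounded in $W^{1,\infty}$ and tend to zero locally. So the error from replacing $\eta$ by $U$ tends to zero.

Every other error contains a factor $\beta-\beta_*$, a derivative of the cutoff, or a factor $\varepsilon^2$. These tend to zero by dominated convergence, using $|U|\le1/\varepsilon$. $\Box$

Choose $\phi\in C_c^\infty(\mathbb R)$ such that $\pi(\Psi)=\int\phi\,u_{\alpha=0,\,j=1}\,d\eta$ does not vanish on the critical mode. This is possible because $g\ne0$.

**Theorem VI.1.** For $(\varepsilon,\beta)$ near $(0,\beta_*)$ and $f\in\mathcal Y$, the problem
$$\mathcal L(b_*)\Psi+b'\mathcal L_1\Psi_*^\varepsilon=f,\qquad \pi(\Psi)=0$$
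has a unique solution $(\Psi,b')\in\mathcal X\times\mathbb R$. It satisfies $\|\Psi\|_{\mathcal X}+|b'|\lesssim\|f\|_{\mathcal Y}$, uniformly in $\varepsilon$ and $\beta$.

*Proof.* Apply Lemma III.1 to (II.4) and then to (II.5). For $\alpha=0$, use instead $\mathcal D_0=\beta D^2$. The only term that is neither of lower order nor $O(\varepsilon)$ is $\cos x\,u_{\eta\eta}$ in (II.5). By (VI.1), it is controlled by the estimate already obtained for $p$. For small $\varepsilon$ we get
$$\|\Psi\|_{\mathcal X}+\sum_{\alpha\ne0,\,j}\langle\alpha\rangle\big\||U|^{1/2}(p,\tilde q)\big\|\lesssim\|f\|_{\mathcal Y}+|b'|+\sum_{\alpha,j}\langle\alpha\rangle\|(p,\tilde q)\|. \tag{VI.3}$$

We reduce the last sum in three steps.

- Modes with large $|\alpha|+|j|$ are absorbed by the left side.
- For $\alpha=0$, invert $\beta D^2$ first in (II.5) and then in (II.4). This bounds $\|(p,\tilde q)_{0j}\|$ by $\|(p,\tilde q)_{\pm1,j}\|$, by the data, and by $O(\varepsilon)\|\Psi\|_{\mathcal X}$.
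- For $\alpha\ne0$, the region where $|U|$ is large is absorbed by the weighted term.

Hence there is $n$, independent of $\varepsilon$, such that
$$\|\Psi\|_{\mathcal X}\lesssim\|f\|_{\mathcal Y}+|b'|+\sum_{|\alpha|,|j|\le n}\|(p,\tilde q)\|_{L^2(|\eta|\le n)}. \tag{VI.4}$$

Suppose the asserted estimate fails. Then there is a sequence with $(\varepsilon,\beta)\to(0,\beta_*)$, $\|\Psi\|_{\mathcal X}+|b'|=1$ and $f\to0$. Along a subsequence, $b'$ converges, and each mode converges weakly in $H^1$ and strongly in $L^2_{\rm loc}$. By (VI.4) the limit is nonzero. By Fatou's lemma its components $Z_j$ are admissible.

For $j\ge2$, $Z_j$ solves (IV.1), so $Z_j=0$ by claim 3 of Theorem IV.1. For $j=1$,
$$\mathcal L^0(b_*)Z_1+b'\partial_b\mathcal L^0Z_*=0 .$$
Claim 2 of that theorem gives $b'=0$. Claim 1 and the normalization then give $Z_1=0$. This is a contradiction, so the estimate holds.

For existence, fix $\varepsilon$ and multiply all terms of $\mathcal L(b_*)$ other than $\mathcal D_0$ by $t\in[0,1]$. The estimate (VI.3) holds for every $t$, and its last sum is a compact seminorm on $\mathcal X$. Thus all these operators are semi-Fredholm, and they have the index of $\mathcal D_0$, which is zero. Adding one unknown and one constraint preserves the index. Injectivity therefore gives surjectivity. $\Box$

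## VII. The Subcritical Steady States

In this section Sobolev norms are normalized by the volume of the box.

**Theorem VII.1 (Subcritical Steady State Theorem).** There are absolute constants $\beta_*,\delta,\nu_0,C>0$ with the following property. Let $0<\nu\le\nu_0$ and $|\nu\gamma^3-\beta_*|\le\delta$. Then (I.1) has a smooth solution of periods $2\pi$, $2\pi$, $2\pi/\gamma$ of the form
$$\mathbf u=\sin y\,e_1+A\sin x\,e_2+\mathbf r,$$
where
$$C^{-1}\nu^{2/3}\le A\le C\nu^{2/3},\qquad \|\mathbf r\|_{L^\infty}\le C\nu,\qquad \|\mathbf r\|_{H^1}\le C\nu^{5/6}.$$
Its least period in $z$ is $2\pi/\gamma$.

*Proof.* We look for a solution of (II.2) in the form
$$\psi=\sigma\Psi+\sigma^2X,\qquad \Psi=\Psi_*^\varepsilon+\Psi',\qquad b=b_*+b',\qquad \sigma=s\varepsilon^2,$$
with $X$ planar and $\pi(\Psi')=0$. By Section II it suffices to solve three equations. The first is
$$\mathcal L(b_*)\Psi'+b'\mathcal L_1\Psi_*^\varepsilon=-\mathcal L(b_*)\Psi_*^\varepsilon-b'\mathcal L_1\Psi'+\sigma N(\Psi,\Psi)+2\sigma^2N(X,\Psi), \tag{VII.1}$$
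taken on the modes $j\ne0$. The second is (V.1) for $X$, with
$$F=F[\Psi]+\sigma^2F[X]. \tag{VII.2}$$
The third is
$$s^2=\beta b/\mu. \tag{VII.3}$$

Define a map on quadruples $(\Psi',b',X,s)$ as follows. Evaluate the right sides of (VII.1) and (VII.2), and the amplitude $b$, at the given quadruple. Solve the two linear problems by Theorems VI.1 and V.1. Then take the new value of $s>0$ from (VII.3).

By Theorem V.1, there is $R_0$ such that
$$\|X\|_+\le R_0,\qquad \mu_*\le\mu\le R_0$$
whenever the hypotheses of its claim 2 hold. Consider the convex set
$$\mathcal C=\Big\{\|\Psi'\|_{\mathcal X}+|b'|\le\delta_1,\quad \pi(\Psi')=0,\quad \|X\|_+\le R_0,\quad \frac{\beta_*b_*}{2R_0}\le s^2\le\frac{2\beta_*b_*}{\mu_*},\quad s>0\Big\}.$$

On $\mathcal C$ we have $\sigma\asymp\varepsilon^2$. By Lemmas VI.1 and VI.2, the right side of (VII.1) has $\mathcal Y$-norm at most
$$o(1)+C\big(\delta_1^2+\varepsilon^{1/3}+\varepsilon^{1/2}\big),$$
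where $o(1)$ refers to $(\varepsilon,\beta)\to(0,\beta_*)$. The source (VII.2) satisfies
$$\|F-\partial_\eta G^\varepsilon\|_-\le o(1)+C(\delta_1+\varepsilon^{1/2}).$$
Choose $\delta_1$ small, and then choose $\varepsilon$ and $|\beta-\beta_*|$ small. The map then sends $\mathcal C$ into itself.

Fix $\varepsilon$, and give $\mathcal C$ the $L^2$ topology on the velocity fields. The set is bounded in $H^1$, and it is closed by Fatou's lemma. Hence it is compact.

The map is continuous in this topology. Indeed, if the inputs converge, the quadratic terms converge as distributions. Any limit point of the outputs then solves the limiting linear problems, and those problems have unique solutions.

Schauder's theorem gives a fixed point. Through (II.1) it yields an $H^1$ weak solution of (I.1), which is smooth by the standard regularity theory for the steady Navier–Stokes equations.

We have $A=\varepsilon^2b$ and $\nu\asymp\varepsilon^3$. The bounds in the proof of Lemma VI.1 give $\|\mathbf r\|_{L^\infty}\lesssim\varepsilon^3$ and $\|\mathbf r\|_{H^1}\lesssim\varepsilon^{5/2}$. Finally, $\pi(\Psi)=\pi(\Psi_*^\varepsilon)\ne0$, so the first spanwise harmonic is present. $\Box$

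**Corollary VII.1.** Fix $L>0$; the cube is the case $L=2\pi$. For all sufficiently small $\nu$, the following hold on $\mathbb T_L$.

1. The laminar flow is linearly stable but not globally stable.
2. Equation (I.1) has at least $c_L\nu^{-1/3}$ solutions, no two of which are related by a translation or a reflection.
3. The basin of attraction of $\mathbf u_L$ does not contain the $H^1$ ball of radius $C\nu^{2/3}$ about $\mathbf u_L$.

*Proof.* Linear stability is Theorem III.1. The number of $\gamma\in(2\pi/L)\mathbb N$ with $|\nu\gamma^3-\beta_*|\le\delta$ is at least $c_L\nu^{-1/3}$. The corresponding solutions have different least periods in $z$. Each of them is steady and lies within $C\nu^{2/3}$ of $\mathbf u_L$ in $H^1$. $\Box$

## VIII. Conclusion

We have proved that the three-dimensional Kolmogorov flow in the cube has non-laminar steady states at all large Reynolds numbers, although it is linearly stable at every Reynolds number. The states consist of three parts:

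- a wave on the boundary of the unstable disk, of size $\nu^{2/3}$;
- streaks of size $\nu$, concentrated near the zeros of the laminar profile;
- the rolls that produce those streaks.

The cycle closes because the same kernel (IV.5) governs both the creation of the rolls and their effect on the wave.

The proof needs the streamwise period to equal the period of the force. It does not cover shorter boxes, plane Couette flow or pipe flow. The constant $\nu_0$ is not explicit. The states have a short spanwise period, so they are not the box-scale states computed in [VG16]. We do not claim that the exponent $2/3$ is the sharp transition threshold.
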